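\documentclass[a4paper,11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\cl{\mathrm{cl}}

\begin{document}

\title[P\'olya's conjecture in large dimension]{P\'olya's conjecture for convex domains\\ of large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that, from some dimension on, every bounded convex domain
  satisfies P\'olya's conjecture for all its Dirichlet eigenvalues: the
  counting function is at most the volume times the spectral density
  of the Laplacian. This follows from an inequality for sets of finite
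  perimeter, in which Weyl's term is corrected by a heat content and a
  perimeter term, with constants independent of the dimension. In the
  same dimensions it gives P\'olya's inequality for all large
  eigenvalues of any such set, with no hypothesis on the billiard flow.
\end{abstract}

\keywords{P\'olya's conjecture, spectral density, Faber--Krahn
  inequality, Weyl law, convex domain, Wiener--Hopf operator}
\subjclass[2020]{35P15, 35P20, 47B35, 52A40}

\maketitle

\section{Introduction and main results}
\label{sec:intro}

Let $\Omega$ be a bounded open set in $\R^d$, and let
$N_\Omega(\lambda)$ be the number of its Dirichlet eigenvalues not
exceeding $\lambda$. The spectral density of the Laplacian on the whole
space is
\[
  F(\lambda)=\|\chi_{-\Delta}(]0,\lambda])\|_{1,\infty}
  =(2\pi)^{-d}\omega_d\,\lambda^{d/2},
\]
where $\omega_d$ is the volume of the unit ball. P\'olya conjectured in
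1954 \cite{Polya54} that Weyl's asymptotic formula is in fact an
inequality,
\begin{equation}
  \label{eq:polya}
  N_\Omega(\lambda)\leq|\Omega|\,F(\lambda)\quad\text{for all }\lambda>0 .
\end{equation}
In a general operator setting, Rumin \cite{Rumin} derives from the
spectral density a Faber--Krahn inequality, and an uncertainty principle
of the form $|\Omega|F(C\lambda)\geq 1/2$ whenever $\Omega$ supports a
state of energy at most $\lambda$. He points out, by a tiling argument,
that only the constants can be improved. For the Laplacian,
\eqref{eq:polya} is the sharp version of this principle, for any number
of states.

The conjecture holds for the first two eigenvalues, by the Faber--Krahn
and Krahn--Szeg\H{o} inequalities. For the whole spectrum it is known on
special domains, such as tiling domains \cite{Polya61}, certain products
\cite{Laptev,HeWang}, balls \cite{FLPS} and the families of
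\cite{FreitasSalavessa}. For any $\Omega$, the inequalities of Berezin
\cite{Berezin} and Li and Yau \cite{LiYau} give \eqref{eq:polya} up to
the factor $(1+2/d)^{d/2}$, which tends to $e$. On convex domains, Frank
and Larson \cite{FrankLarson} extended Berezin's inequality to some
Riesz means of order less than one, whereas \eqref{eq:polya} is the case
of order zero. To our knowledge there is no dimension $d\geq2$ in which
\eqref{eq:polya} was known for all convex domains.

\smallskip

Our main result settles the convex case in large dimension. We write
$P(\Omega)$ for the perimeter of $\Omega$. A constant is called absolute
if it depends on nothing, and in particular not on $d$.

\begin{thm}
  \label{thm:convex}
  There are absolute constants $d_0$ and $c>0$ such that, for
  $d\geq d_0$, every bounded convex domain $\Omega\subset\R^d$ satisfies
  P\'olya's conjecture. More precisely, for all $\lambda>0$,
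  \begin{equation}
    \label{eq:convex}
    N_\Omega(\lambda)\leq|\Omega|\,F(\lambda)
    \Bigl(1-c\,\min\Bigl\{1,\sqrt{\tfrac d\lambda}\,
    \frac{P(\Omega)}{|\Omega|}\Bigr\}\Bigr).
  \end{equation}
\end{thm}

The correction in \eqref{eq:convex} has the same order as the second
term of Weyl's law, both in $\lambda$ and in $d$. Convexity is used only
to estimate the heat content
\[
  \mathcal H_\Omega(\ell)=\E\,|\Omega\setminus(\Omega+\ell Z)|
  =(2\pi)^{-d}\int|\widehat{1_\Omega}(\xi)|^2
  \bigl(1-e^{-\ell^2|\xi|^2/2}\bigr)d\xi ,
\]
where $Z$ is a standard Gaussian vector of $\R^d$. The spectral part of
the argument is the following general inequality.

\begin{thm}
  \label{thm:general}
  There are absolute constants $d_1$ and $c,C>0$ such that, for
  $d\geq d_1$, every bounded open set $\Omega\subset\R^d$ of finite
  perimeter and every $\lambda>0$,
  \begin{equation}
    \label{eq:general}
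    N_\Omega(\lambda)\leq F(\lambda)\Bigl(|\Omega|
    -c\,\mathcal H_\Omega\bigl(\sqrt{d/2\lambda}\bigr)
    +C\lambda^{-1/2}P(\Omega)\Bigr).
  \end{equation}
\end{thm}

For small $\ell$ the heat content is about $\ell P(\Omega)/\sqrt{2\pi}$.
The gain in \eqref{eq:general} then exceeds the loss by a factor of
order $\sqrt d$. This also gives results on non-convex sets.

\begin{cor}
  \label{cor:large}
  There are absolute constants $d_0$ and $C$ such that the following
  holds for $d\geq d_0$.

  $\bullet$ Every bounded open set of finite perimeter in $\R^d$
  satisfies $N_\Omega(\lambda)\leq|\Omega|F(\lambda)$ for all large
  enough $\lambda$.

  $\bullet$ If $\partial\Omega$ is $C^2$ and satisfies the interior and
  exterior ball conditions with radius $r$, this inequality holds for
  all $\lambda\geq Cd^2/r^2$.
\end{cor}

The usual route to the first assertion is Ivrii's two-term formula
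\cite{Ivrii}, which needs a smooth boundary and a set of periodic
billiard trajectories of measure zero. In the second assertion, the
threshold is comparable to the first eigenvalue of the ball of radius
$r$.

\medskip

The proof treats a fixed number $k$ of coordinates semiclassically and
regards the others as an internal degree of freedom. Integration over
the first $k$ momenta turns the counting function into a Riesz mean of
the slices of $\Omega$, to which a Berezin inequality with remainder
applies. This use of operator-valued potentials comes from Laptev
\cite{Laptev} and Laptev and Weidl \cite{LaptevWeidl}. For a counting
function the first step cannot be exact. The point is to make its error
depend only on the variation of $\Omega$ in the $k$ chosen directions,
which is of order $P(\Omega)/\sqrt d$ on average. No logarithmic loss
can be afforded there.

For a compact positive operator $K$, let $n(K)$ be the number of its
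eigenvalues greater than $1$. We write $\|\cdot\|_1$ for the trace norm.

\begin{thm}
  \label{thm:operator}
  Let $k=16$. Let $\Phi$ be a smooth compactly supported function on
  $\R^k$ with values in the positive trace class operators on a
  separable Hilbert space $\mathcal K$, and set
  $V(\Phi)=\sum_{a=1}^k\int\|\partial_a\Phi(x)\|_1dx$. Then, on
  $L^2(\R^k;\mathcal K)$,
  \begin{equation}
    \label{eq:operator}
    n\bigl(e^{\Delta/2}\,\Phi\,e^{\Delta/2}\bigr)\leq
    \frac{\omega_k}{(2\pi)^k}\int_{\R^k}
    \tr\bigl(\log\Phi(x)\bigr)_+^{k/2}dx+C\,V(\Phi)
  \end{equation}
  with an absolute constant $C$.
\end{thm}

Section~\ref{sec:average} shows that such an estimate holds after
averaging over a monotone family of symbols. Section~\ref{sec:paste}
removes the averaging by cutting and pasting symbols in momentum space.
Theorem~\ref{thm:general} is proved in Section~\ref{sec:proof}, and its
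consequences in Section~\ref{sec:convex}. The dimension $d_0$ is
effective but large, and we have not computed it. We do not prove the
conjecture for arbitrary domains; see Remark~\ref{rem:limits}.

\section{Determinants and averaged counting functions}
\label{sec:average}

In this section and the next, $k$ and $\Phi$ are as in
Theorem~\ref{thm:operator}, $V=V(\Phi)$, $D=-i\nabla$, and $C$ denotes
absolute constants. If $E(x)$ is a self-adjoint trace class valued
function, splitting it into positive and negative parts gives
\begin{equation}
  \label{eq:trace}
  \|f(D)\,E\,\bar f(D)\|_1\leq(2\pi)^{-k}\|f\|_2^2\int\|E(x)\|_1dx .
\end{equation}
For a function $\tau$ on $\R^k$, with $e^{-\tau}$ bounded and
integrable, and for a bounded operator $X\geq0$, set
\[
  K(\tau,X)=e^{-\tau(D)/2}Xe^{-\tau(D)/2}.
\]
When $\tau$ is real and this operator is trace class, we put
\[
  n(\tau,X)=n(K(\tau,X)),\qquad
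  n_\cl(\tau)=(2\pi)^{-k}\iint n\bigl(e^{-\tau(p)}\Phi(x)\bigr)dx\,dp .
\]
The number $n(\tau,X)$ increases with $X$. It decreases with $\tau$,
since $K(\tau,X)$ has the same non-zero eigenvalues as
$X^{1/2}e^{-\tau(D)}X^{1/2}$. Inequality \eqref{eq:operator} compares
$n(\tau,\Phi)$ and $n_\cl(\tau)$ for $\tau=|p|^2$.

We begin with complex symbols. The derivative in Planck's constant used
below is suggested by Stubbe's monotonicity argument \cite{Stubbe}.

\begin{prop}
  \label{prop:det}
  Let $\tau$ be a complex $C^1$ function such that $\re\tau$ is bounded
  below and
  \[
    0<\varepsilon\leq-\im\tau\leq1,\qquad|\nabla\tau|\leq\Lambda,\qquad
    A=\int e^{-\re\tau}dp<\infty .
  \]
  Let $B\geq0$ be bounded, with $b=\tr K(\re\tau,B)<\infty$. Define
  \[
    \mathcal R(\tau)=\log\det\bigl(1-K(\tau,\Phi+B)\bigr)
    -(2\pi)^{-k}\iint\log\det\bigl(1-e^{-\tau(p)}\Phi(x)\bigr)dx\,dp,
  \]
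  the logarithms being continued from $0$ along $z(\Phi+B)$ and $z\Phi$,
  $0\leq z\leq1$. Then
  \begin{equation}
    \label{eq:det}
    |\mathcal R(\tau)|\leq C\bigl(\varepsilon^{-3}\Lambda AV+\varepsilon^{-1}b\bigr).
  \end{equation}
\end{prop}

\begin{proof}
  Write $\Gamma=e^{-\tau}$ and $u=(\Gamma/|\Gamma|)(D)$. For any trace
  class $K\geq0$ one has $\im(u^*-K)\leq-\sin\varepsilon$, hence
  \begin{equation}
    \label{eq:inverse}
    \|(1-uK)^{-1}\|\leq2/\varepsilon .
  \end{equation}
  The first determinant is $\det(1-uK(\re\tau,\Phi+B))$. By
  \eqref{eq:inverse} its logarithm is well defined on the convex set of
  positive perturbations, and removing $B$ changes it by at most
  $2b/\varepsilon$. So we may assume $B=0$.

  For $0<h\leq1$, let $K_h$ and $K_{h,a}$ be the operators $\Phi$ and
  $\partial_a\Phi$ multiplied on both sides by $|\Gamma|^{1/2}(hD)$. Let
  $u_h=(\Gamma/|\Gamma|)(hD)$ and
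  $v_{h,a}=(\partial_a\Gamma/|\Gamma|)(hD)$. Write
  $\Phi(x)=\int e^{iq\cdot x}\widehat\Phi(q)dq$. In momentum variables,
  $I_m(h)=h^k\tr(u_hK_h)^m$ is equal to
  \[
    \int_{\R^k}\int_{q_1+\dots+q_m=0}\ \prod_{j=0}^{m-1}
    \Gamma\bigl(p-h(q_1+\dots+q_j)\bigr)\,
    \tr\bigl(\widehat\Phi(q_1)\cdots\widehat\Phi(q_m)\bigr)\,dq\,dp .
  \]
  This is a $C^1$ function on $[0,1]$, with
  $I_m(0)=(2\pi)^{-k}\iint\tr(\Gamma(p)\Phi(x))^m$. Differentiating the
  product gives
  \[
    I_m'(h)=ih^k\sum_a\sum_{1\leq r\leq j<m}
    \tr\Bigl[(u_hK_h)^{r-1}u_hK_{h,a}\,(u_hK_h)^{j-r}\,
    v_{h,a}K_h\,(u_hK_h)^{m-1-j}\Bigr].
  \]
  Let $\mathcal R_z$ be the quantity $\mathcal R(\tau)$ for $z\Phi$, and
  $Z_h=(1-zu_hK_h)^{-1}$. For small $z$ we obtain
  \[
    -\partial_z\mathcal R_z=\sum_{m\geq1}z^{m-1}\bigl(I_m(1)-I_m(0)\bigr)
    =i\sum_a\int_0^1h^k\tr\bigl[Z_h\,u_hK_{h,a}\,Z_h\,v_{h,a}\,zK_hZ_h\bigr]dh .
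  \]
  The first and last members are holomorphic near $[0,1]$, by
  \eqref{eq:inverse} and because $\|K_h\|$ is bounded uniformly in $h$.
  They therefore agree on $[0,1]$. On this interval
  \[
    \|Z_h\|\leq2/\varepsilon,\qquad
    \|zK_hZ_h\|=\|Z_h-1\|\leq3/\varepsilon,\qquad\|v_{h,a}\|\leq\Lambda ,
  \]
  while \eqref{eq:trace} gives $\sum_ah^k\|K_{h,a}\|_1\leq AV$.
  Integration in $z$ yields \eqref{eq:det}.
\end{proof}

Note that \eqref{eq:det} does not involve the operator norm of $\Phi$.
We now pass to real symbols by an almost analytic extension, as in the
Helffer--Sj\"ostrand formula \cite{HS}, but in the parameter of a
monotone family. Fix $\beta\in C_c^\infty(]0,1[)$ with $\beta\geq0$ and
$\int\beta=1$.

\begin{prop}
  \label{prop:average}
  Let $\theta_s(p)$ be real, smooth and bounded below on
  $[0,1]\times\R^k$. Suppose that, for some $\Lambda\geq1$,
  \[
    -\partial_s\theta\geq\Lambda^{-1},\qquad
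    |\partial_s^j\theta|\leq\Lambda\quad(1\leq j\leq5),\qquad
    |\nabla_p\partial_s^j\theta|\leq\Lambda\quad(0\leq j\leq5).
  \]
  Let $B\geq0$ be bounded, and suppose that $A=\int e^{-\theta_1}dp$ and
  $b=\tr K(\theta_1,B)$ are finite. Then
  \begin{equation}
    \label{eq:average}
    \Bigl|\int_0^1\bigl(n(\theta_s,\Phi+B)-n_\cl(\theta_s)\bigr)\beta(s)ds\Bigr|
    \leq C\Lambda^7(AV+b).
  \end{equation}
\end{prop}

\begin{proof}
  Put $Y=AV+b$ and $\sigma_0=1/(4\Lambda)$. For $0<\varepsilon\leq1/4$
  and $0\leq\sigma\leq\sigma_0$, set
  \[
    \tau_{s,\sigma}=\sum_{j=0}^4\frac{(i\sigma)^j}{j!}\partial_s^j\theta-i\varepsilon,
    \qquad
    \tilde\beta(s,\sigma)=\sum_{j=0}^3\frac{(i\sigma)^j}{j!}\beta^{(j)}(s).
  \]
  With $\bar\partial=\partial_s+i\partial_\sigma$ one has
  $\bar\partial\tau_{s,\sigma}=\sigma^4\partial_s^5\theta/24$ and
  $|\bar\partial\tilde\beta|\leq C\sigma^3$.

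  Let $\sigma>0$ and let $w$ be complex with
  $|w|\leq\sigma/(4\Lambda^2)$. The symbol
  $\tau=\tau_{s,\sigma}+w\,\partial_s^5\theta$ satisfies
  \[
    \frac{\sigma}{4\Lambda}\leq-\im\tau\leq1,\qquad
    \re\tau\geq\theta_1-1,\qquad|\nabla\tau|\leq C\Lambda .
  \]
  So $|\mathcal R(\tau)|\leq C\Lambda^4\sigma^{-3}Y$ by
  Proposition~\ref{prop:det}. Since $\mathcal R(\tau)$ is holomorphic in
  $w$, Cauchy's inequality shows that
  $R(s,\sigma)=\mathcal R(\tau_{s,\sigma})$ satisfies
  \[
    |R|\leq C\Lambda^4\sigma^{-3}Y,\qquad|\bar\partial R|\leq C\Lambda^6Y .
  \]
  For fixed $\varepsilon$, $R$ is continuous up to $\sigma=0$. As
  $\tilde\beta$ has compact support in $s$,
  \[
    \Bigl|\int\beta(s)R(s,0)ds\Bigr|\leq
    \int|\tilde\beta R|(s,\sigma_0)\,ds
    +\int_0^{\sigma_0}\!\!\int|\bar\partial(\tilde\beta R)|\,ds\,d\sigma
    \leq C\Lambda^7Y,
  \]
  uniformly in $\varepsilon$.

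  It remains to let $\varepsilon\to0$ in the imaginary part. At
  $\sigma=0$, an eigenvalue $t$ of $K(\theta_s,\Phi+B)$, or of
  $e^{-\theta_s(p)}\Phi(x)$, contributes $\arg(1-e^{i\varepsilon}t)$.
  This is bounded by $C\min(t,1)$, and it tends to $-\pi$ if $t>1$ and
  to $0$ if $t<1$. The positive eigenvalues increase strictly with $s$,
  so the case $t=1$ occurs on a null set. Dominated convergence gives
  \eqref{eq:average}.
\end{proof}

\section{Cutting and pasting in momentum space}
\label{sec:paste}

We shall shrink the symbol $|p|^2$ to a narrow well, one half-line at a
time. At each step we exchange half of the symbol with half of an
auxiliary one. This is done by rotating two copies of the Hilbert space,
a device familiar from relative index theorems \cite{GL}. The auxiliary
symbols depend on a parameter on one side of the cut only. But a
translation in momentum commutes with $\Phi$, and it turns them into
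families that are monotone everywhere, to which
Proposition~\ref{prop:average} applies.

\subsection{Symbols and errors}

Fix a smooth non-increasing function $\zeta$, equal to $1$ on
$]-\infty,1]$ and to $0$ on $[2,+\infty[$. For $\kappa>0$, let
$L=\kappa+\kappa^{-1}$ and
\[
  t_\kappa(u)=\int_0^{|u|}\Bigl(2r\,\zeta(r/\kappa)
  +L\bigl(1-\zeta(r/\kappa)\bigr)\Bigr)dr .
\]
Thus $t_\kappa(u)=u^2$ for $|u|\leq\kappa$, and $t_\kappa$ is affine for
$|u|\geq2\kappa$. Set $M=2\cdot4^k$.

A \emph{symbol of stage $\kappa$} is a sum $\tau(p)=\sum_at^{[a]}(p_a)$
in which each profile $t^{[a]}$ is equal, on each of the two half-lines,
to $t_\kappa$ or to $t_{M\kappa}$. Such a profile $t$ satisfies
\begin{equation}
  \label{eq:profile}
  \begin{gathered}
    |t^{(j)}|\leq CL^j\quad(1\leq j\leq6),\qquad
    t'(u)\geq\kappa/2\quad\text{for }u\geq\kappa/4,\\
    \int e^{-t/2}du\leq C\min(\kappa,1).
  \end{gathered}
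\end{equation}
A \emph{move} replaces $t_{M\kappa}$ by $t_\kappa$ on one half-line of
one coordinate. In $2k$ moves one passes from $\sum_at_{M\kappa}(p_a)$
to $\sum_at_\kappa(p_a)$.

An \emph{error of mass $\mu$ and slope $\gamma$} is a finite sum
\[
  B=\sum_j\varphi_j(D)\,E_j(x)\,\varphi_j(D),
\]
where the $E_j$ are bounded functions with positive trace class values,
the $\varphi_j$ are real and smooth, and
\[
  \sum_j\int\tr E_j(x)dx\leq\mu,\qquad|\varphi_j|\leq1,\qquad
  |\nabla\varphi_j|\leq\gamma .
\]
Finally put $C_0=\pi\sup|\zeta'|$ and
$A_\kappa=\min(\kappa,1)^ke^{-\kappa^2/128}$.

\subsection{The effect of one move}

\begin{prop}
  \label{prop:move}
  Let $\tau'$ be obtained from a symbol $\tau$ of stage $\kappa$ by a
  move. Let $B$ be an error of mass $\mu$ and slope
  $\gamma\leq4kC_0/\kappa$. Then there is an error $B'$ of mass
  $2\mu+CV/\kappa$ and slope $\gamma+C_0/\kappa$ such that
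  \begin{equation}
    \label{eq:move}
    n(\tau,\Phi+B)-n_\cl(\tau)\leq n(\tau',\Phi+B')-n_\cl(\tau')
    +CL^{14}A_\kappa(LV+\mu).
  \end{equation}
\end{prop}

\begin{proof}
  By symmetry we may suppose that the move concerns the half-line
  $p_1>0$. Then $\tau=\tau'$ for $p_1\leq\kappa$. For $0\leq r\leq1/L$,
  define
  \[
    \tau_r=\tau+\kappa^2\zeta(8p_1/\kappa)-r\psi(p_1),\qquad
    \psi(u)=C_1L\,\zeta(4u/\kappa),
  \]
  where the absolute constant $C_1$ is chosen below. Define $\tau_r'$
  from $\tau'$ in the same way. These modifications are supported in
  $p_1\leq\kappa/2$.

  \smallskip
  $\bullet$ \emph{Exchange of the two halves.} Let $\chi_1=\cos\alpha$
  and $\chi_2=\sin\alpha$, where
  $\alpha=\frac\pi2(1-\zeta(2p_1/\kappa))$, and let
  \[
    U=\begin{pmatrix}\chi_1(D)&-\chi_2(D)\\ \chi_2(D)&\chi_1(D)\end{pmatrix}.
  \]
  For $p_1\leq\kappa/2$ the angle $\alpha$ vanishes, $\tau=\tau'$ and
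  $\tau_r'=\tau_r$. For $\kappa/2\leq p_1\leq\kappa$ the four symbols
  agree. For $p_1\geq\kappa$ the angle is $\pi/2$, $\tau=\tau_r$ and
  $\tau_r'=\tau'$. Therefore
  \begin{equation}
    \label{eq:rotate}
    e^{-\tau/2}\oplus e^{-\tau_r'/2}
    =U^*\bigl(e^{-\tau'/2}\oplus e^{-\tau_r/2}\bigr)U,
    \qquad
    n_\cl(\tau)+n_\cl(\tau_r')=n_\cl(\tau')+n_\cl(\tau_r).
  \end{equation}

  We next commute $U$ with $\Phi$. For $\chi=\chi_1$ or $\chi_2$, write
  $\chi'(u)=\int e^{iyu}\phi(y)dy$, with $\int|\phi|\leq C/\kappa$.
  Comparing kernels in momentum space, one finds
  \[
    [\chi(D_1),\Phi]=-i\int\phi(y)\int_0^1
    e^{i\rho yD_1}\,\partial_1\Phi\;e^{i(1-\rho)yD_1}\,d\rho\,dy .
  \]
  Let $|\partial_1\Phi|$ be the operator absolute value. The
  Cauchy--Schwarz inequality gives
  \[
    |\langle v,[\chi(D_1),\Phi]v'\rangle|\leq\langle v,Ev\rangle+\langle v',Ev'\rangle
  \]
  for both choices of $\chi$, where $E(x)$ is an integral of translates
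  of $|\partial_1\Phi|$ and $\int\tr E\leq CV/\kappa$. Since
  $U\Phi U^*-\Phi=[U,\Phi]U^*$, it follows that
  \[
    U(\Phi\oplus\Phi)U^*\leq\Phi\oplus\Phi+2(E\oplus E)+2\,U(E\oplus E)U^* .
  \]
  Moreover $U(X\oplus0)U^*\leq2(\chi_1X\chi_1\oplus\chi_2X\chi_2)$ for
  any $X\geq0$, and likewise for $0\oplus X$ with $\chi_1,\chi_2$
  exchanged. Hence
  \[
    U\bigl((\Phi+B)\oplus\Phi\bigr)U^*\leq(\Phi+B')\oplus(\Phi+B''),
  \]
  where, with $B_0=2E+4\chi_1E\chi_1+4\chi_2E\chi_2$,
  \[
    B'=2\chi_1B\chi_1+B_0,\qquad B''=2\chi_2B\chi_2+B_0 .
  \]
  Both are errors of the announced mass and slope, and they do not
  depend on $r$. Together with \eqref{eq:rotate} this gives, for all
  $r$,
  \begin{equation}
    \label{eq:swap}
    \begin{split}
      n(\tau,\Phi+B)-n_\cl(\tau)\leq{}&n(\tau',\Phi+B')-n_\cl(\tau')\\
      &+\bigl[n(\tau_r,\Phi+B'')-n_\cl(\tau_r)\bigr]
      -\bigl[n(\tau_r',\Phi)-n_\cl(\tau_r')\bigr].
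    \end{split}
  \end{equation}

  \smallskip
  $\bullet$ \emph{Translation.} Put $r=s/L$ with $0\leq s\leq1$, and
  \[
    \theta_s(p)=\tau_r(p-re_1).
  \]
  Let $t$ be the first profile of $\tau$, and $u=p_1-r$. Since
  $\psi'\leq0$,
  \[
    -L\,\partial_s\theta\geq\psi(u)+t'(u)+8\kappa\,\zeta'(8u/\kappa).
  \]
  For $u\geq\kappa/4$ the right side is at least $\kappa/2$, by
  \eqref{eq:profile}. For $u\leq\kappa/4$ it is at least $(C_1-C)L$,
  and we fix $C_1$ so that this exceeds $L$. Thus
  $-\partial_s\theta\geq1/(2L^2)$ everywhere. From \eqref{eq:profile}
  and $\kappa,\kappa^{-1}\leq L$ we also get
  \[
    |\partial_s^j\theta|\leq C\quad(1\leq j\leq5),\qquad
    |\nabla_p\partial_s^j\theta|\leq CL\quad(0\leq j\leq5).
  \]
  So Proposition~\ref{prop:average} applies with $\Lambda=CL^2$. The
  first profile of $\tau_r$ is at least $t/2+\kappa^2/128-C$, as one
  sees by separating $u\leq\kappa/8$ from $u\geq\kappa/8$. Hence
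  $\int e^{-\theta_1}\leq CA_\kappa$. The same statements hold for the
  family built from $\tau_r'$.

  Conjugation by $e^{irx_1}$ translates all Fourier multipliers by
  $re_1$ and fixes the multiplication operators. Consequently
  \[
    n_\cl(\tau_r)=n_\cl(\theta_s),\qquad
    n(\tau_r,\Phi+B'')=n(\theta_s,\Phi+B''_r),
  \]
  where $B''_r$ is obtained from $B''=\sum\varphi_jE_j\varphi_j$ by
  translating each $\varphi_j$. Write the translate of $\varphi_j$ as
  $\varphi_j$ minus an integral of translates of $\partial_1\varphi_j$.
  By the Cauchy--Schwarz inequality, $B''_r\leq B^*$ for all
  $r\in[0,1/L]$, with
  \[
    B^*=2B''+\frac2L\sum_j\int_0^{1/L}
    \partial_1\varphi_j(D-\rho e_1)\,E_j\,\partial_1\varphi_j(D-\rho e_1)\,d\rho .
  \]
  The slope of $B''$ is at most $C/\kappa\leq CL$, so \eqref{eq:trace}
  gives $\tr K(\theta_1,B^*)\leq CA_\kappa(\mu+LV)$.

  Now average \eqref{eq:swap} against $\beta(s)ds$. Apply
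  Proposition~\ref{prop:average} with $B^*$ to the first bracket, and
  with $0$ to the second. This gives \eqref{eq:move}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:operator}}

Let $\tau^\kappa=\sum_at_\kappa(p_a)$. Choose a power $\kappa_0\geq1$ of
$M$ such that $e^{\kappa_0^2}>\sup_x\|\Phi(x)\|$. Then
$\tau^{\kappa_0}\leq|p|^2$, with equality when all $|p_a|\leq\kappa_0$,
and $\tau^{\kappa_0}\geq\kappa_0^2$ elsewhere. Therefore
\[
  n(|p|^2,\Phi)\leq n(\tau^{\kappa_0},\Phi),\qquad
  n_\cl(|p|^2)=n_\cl(\tau^{\kappa_0}).
\]

Starting from $B=0$, perform the $2k$ moves of each stage
$\kappa=\kappa_0/M,\ \kappa_0/M^2,\dots$ During stage $\kappa$ the slope
is at most $2kC_0\kappa^{-1}(1+M^{-1}+\cdots)\leq4kC_0/\kappa$, as
required. If the mass is at most $C_2V/(M\kappa)$ at the beginning of
this stage, then during the stage it is at most
\[
  4^k\Bigl(\frac{C_2V}{M\kappa}+\frac{CV}{\kappa}\Bigr)\leq\frac{C_2V}{\kappa},
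\]
provided that $C_2\geq2\cdot4^kC$. By induction this bound holds at
every stage. Summing \eqref{eq:move}, we find at the end of stage
$\kappa$ an error $B_\kappa$ of mass $C_2V/\kappa$ such that
\[
  n(|p|^2,\Phi)-n_\cl(|p|^2)\leq n(\tau^\kappa,\Phi+B_\kappa)
  +CV\sum_{j\in\mathbb Z}(M^j+M^{-j})^{15}A_{M^j}.
\]
The series converges because $k=16$. By \eqref{eq:trace} and
\eqref{eq:profile},
\[
  n(\tau^\kappa,\Phi+B_\kappa)\leq\tr K(\tau^\kappa,\Phi+B_\kappa)
  \leq C\kappa^k\Bigl(\int\tr\Phi+V/\kappa\Bigr),
\]
which tends to $0$ with $\kappa$. Since $n_\cl(|p|^2)$ is the first term
on the right of \eqref{eq:operator}, the theorem is proved. \qed

\section{Proof of the main inequality}
\label{sec:proof}

We prove Theorem~\ref{thm:general}. By scaling we may take
$\lambda=d/2$, and we abbreviate $F=F(d/2)$. The right side of
\eqref{eq:general} is continuous in $\lambda$, so it is enough to bound
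the number $N$ of eigenvalues strictly less than $d/2$.

For $j\in\{0,k,k+1\}$, let $\mu_j(t)dt$ be the image of the measure
$(2\pi)^{j-d}d\eta$ on $\R^{d-j}$ under $\eta\mapsto|\eta|^2-d/2$. Then
\[
  \mu_j(t)=c_{d,j}\,F\,(1+2t/d)_+^{(d-j)/2-1},\qquad
  \lim_{d\to\infty}c_{d,j}=(4\pi)^{j/2}.
\]
Hence, for $d\geq d_1$ and with absolute constants,
\begin{equation}
  \label{eq:density}
  \mu_j(t)\leq CF\max(e^t,e^{t/2})\quad\text{on }\R,\qquad
  \mu_j(t)\geq cF\quad\text{on }[-6,0].
\end{equation}
These bounds are the reason why the constants below do not depend on the
dimension.

\subsection{Reduction to the slices}

Let $m=d-k$. Write points as $(x,y)\in\R^k\times\R^m$ and momenta as
$(p,\eta)$, and put $T=|\eta|^2-d/2$. For $0<\delta\leq1/8$, define a
Fourier multiplier on $\R^m$ by
\[
  g=e^{-\delta T}\quad\text{if }T\leq0,\qquad
  g=(1-\delta T)_+\quad\text{if }T\geq0 .
\]
In both cases $G=e^{-\delta|p|^2}g$ satisfies
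\[
  G\geq1-\delta\bigl(|p|^2+|\eta|^2-d/2\bigr).
\]
Let $v\neq0$ be a combination of eigenfunctions with eigenvalues less
than $d/2$, extended by zero. Then $\langle v,Gv\rangle>\|v\|^2$.
Therefore
\[
  N\leq n(1_\Omega G1_\Omega)=n(G^{1/2}1_\Omega G^{1/2})
  =n\bigl(e^{\delta\Delta_x/2}\,\Phi\,e^{\delta\Delta_x/2}\bigr),
\]
where $\Phi(x)=g^{1/2}1_{\Omega_x}g^{1/2}$ acts on
$\mathcal K=L^2(\R^m)$ and $\Omega_x=\{y\mid(x,y)\in\Omega\}$.

Replace $1_\Omega$ by a mollification $w$. By \eqref{eq:density},
$\int g\,d\mu_k\leq C_\delta F$. As in \eqref{eq:trace}, the
corresponding function $\Phi_w$ then satisfies
\[
  \int\|\partial_a\Phi_w\|_1dx\leq C_\delta F\int|\partial_aw|
  \leq C_\delta F\int_{\partial^*\Omega}|\nu_a|,
\]
where $\nu$ is the unit normal to the reduced boundary
$\partial^*\Omega$. Apply Theorem~\ref{thm:operator} after a dilation in
$x$, and let $w\to1_\Omega$ in $L^1$. The count $n$ is lower
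semicontinuous. The function
\[
  f(t)=(\log t)_+^8
\]
is Lipschitz, so $\tr f(\cdot)$ is continuous in trace norm on positive
operators. We obtain
\begin{equation}
  \label{eq:slices}
  N\leq\frac{\omega_k}{(2\pi)^k\delta^{8}}\int\tr f\bigl(1_{\Omega_x}g1_{\Omega_x}\bigr)dx
  +C_\delta F\sum_{a=1}^k\int_{\partial^*\Omega}|\nu_a| .
\end{equation}

\subsection{A Berezin inequality with remainder}

The function $f$ is convex only on $[0,e^7]$. We show that, for small
$\delta$, its convex part prevails. The underlying identity is that of
Berezin \cite{Berezin}; see Laptev and Safarov \cite{LaptevSafarov} for
remainder estimates of this kind.

\begin{prop}
  \label{prop:berezin}
  There are absolute constants $\delta\in\,]0,1/8]$ and $c>0$ such that,
  for every bounded measurable $S\subset\R^m$,
  \begin{equation}
    \label{eq:berezin}
    \tr f(1_Sg1_S)\leq\tr\bigl(1_Sf(g)1_S\bigr)-cF\,q(S),
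  \end{equation}
  where $q(S)=(2\pi)^{-m}\int|\widehat{1_S}(\eta)|^2\min(|\eta|^2,1)\,d\eta$.
\end{prop}

\begin{proof}
  Write $\Pi=1_S$. For real multipliers $h_1,h_2\in L^2\cap L^\infty$,
  set
  \begin{equation}
    \label{eq:Q}
    \begin{split}
      Q(h_1,h_2)&=\tr\bigl(\Pi h_1(1-\Pi)h_2\Pi\bigr)\\
      &=\frac{1}{2(2\pi)^{2m}}\iint|\widehat{1_S}(\eta-\eta')|^2
      \bigl(h_1(\eta)-h_1(\eta')\bigr)\bigl(h_2(\eta)-h_2(\eta')\bigr)d\eta\,d\eta' .
    \end{split}
  \end{equation}
  Let $(v_j)$ be an orthonormal basis of $L^2(S)$ made of eigenvectors
  of $\Pi g\Pi$, with eigenvalues $b_j$. Let $\pi_j$ be the spectral
  measure of $g$ in the state $v_j$. It is a probability measure with
  mean $b_j$. So, for a $C^1$ function $\phi$ vanishing at $0$,
  \[
    \mathcal D(\phi):=\tr\bigl(\Pi\phi(g)\Pi\bigr)-\tr\phi(\Pi g\Pi)
    =\sum_j\int\bigl[\phi(a)-\phi(b_j)-\phi'(b_j)(a-b_j)\bigr]d\pi_j(a).
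  \]
  Split $f=f_1-f_2$, where $f_1''=(f'')_+$, $f_2''=(f'')_-$, and both
  functions vanish near $0$. Since $f''=8t^{-2}(\log t)^6(7-\log t)$ for
  $t>1$, the function $f_2''$ is bounded and supported in
  $[e^7,+\infty[$.

  \smallskip
  $\bullet$ \emph{The convex part.} Let
  $\psi(a)=\min\{1,(\delta^{-1}\log a-1)_+\}$. It is constant on either
  side of $[e^\delta,e^{2\delta}]$, and on this interval
  $|\psi'|\leq1/\delta$ and $f_1''\geq c\delta^6$. Hence
  \[
    f_1(a)-f_1(b)-f_1'(b)(a-b)\geq c\delta^8\bigl(\psi(a)-\psi(b)\bigr)^2 .
  \]
  Put $h=\psi(g)=\min\{1,(-T-1)_+\}$, which does not depend on $\delta$.
  Then
  \[
    \mathcal D(f_1)\geq c\delta^8\sum_j\|(h-\psi(b_j))v_j\|^2
    \geq c\delta^8\sum_j\|(1-\Pi)hv_j\|^2=c\delta^8Q(h,h).
  \]
  To bound $Q(h,h)$ from below, consider a translation by $\rho e$, with
  $|e|=1$ and $\rho>0$. If $1\leq\eta\cdot e\leq2$ and
  $-2\leq T\leq-3/2$, the translation increases $T$ by at least $2\rho$.
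  So it decreases $h$ by at least $\min(2\rho,1/2)$. By
  \eqref{eq:density} with $j=k+1$, these $\eta$ form a set of measure at
  least $cF$ for $(2\pi)^{-m}d\eta$. Thus \eqref{eq:Q} gives
  $Q(h,h)\geq cF\,q(S)$, and
  \[
    \mathcal D(f_1)\geq c\,\delta^8F\,q(S).
  \]

  \smallskip
  $\bullet$ \emph{The concave part.} By convexity of $f_2$, and since
  $(g-b_j)v_j=(1-\Pi)gv_j$,
  \[
    \mathcal D(f_2)\leq\sum_j\int\bigl(f_2'(a)-f_2'(b_j)\bigr)(a-b_j)\,d\pi_j(a)
    =Q\bigl(f_2'(g),g\bigr).
  \]
  For $a,a'\geq0$ one has
  \[
    \bigl(f_2'(a)-f_2'(a')\bigr)(a-a')\leq C\bigl((a-e^6)_+-(a'-e^6)_+\bigr)^2 .
  \]
  Indeed, if $a\geq a'$ the left side vanishes unless $a\geq e^7$, and
  then $a-a'\leq2(a-\max(a',e^6))$. So
  $\mathcal D(f_2)\leq CQ(h_2,h_2)$ with $h_2=(g-e^6)_+$.

  This radial function is supported in $T\leq-6/\delta$. On its support
  $h_2\leq g$ and $|\nabla h_2|^2\leq2d\,\delta^2g^2$. By rotation
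  invariance, the square integral of any directional derivative of $h_2$
  is $1/m$ times that of its gradient. Using \eqref{eq:density},
  \[
    (2\pi)^{-m}\int|h_2(\eta+\rho e)-h_2(\eta)|^2d\eta
    \leq C\min(\rho^2,1)\int_{t\leq-6/\delta}e^{-2\delta t}\mu_k(t)dt
    \leq CFe^{-1/\delta}\min(\rho^2,1).
  \]
  Therefore $\mathcal D(f_2)\leq Ce^{-1/\delta}F\,q(S)$.

  \smallskip
  Altogether $\mathcal D(f)\geq(c\delta^8-Ce^{-1/\delta})F\,q(S)$, where
  $c$ and $C$ are independent of $\delta$ and $d$. It remains to fix
  $\delta$ small enough.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

Take $\delta$ from Proposition~\ref{prop:berezin}. Since
$f(g)=\delta^8T_-^{k/2}$, and $\omega_kT_-^{k/2}$ is the volume of
$\{p\mid|p|^2+T\leq0\}$,
\[
  \frac{\omega_k}{(2\pi)^k\delta^8}\tr\bigl(1_Sf(g)1_S\bigr)=F\,|S| .
\]
Insert \eqref{eq:berezin} in \eqref{eq:slices} and use Plancherel's
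formula in $x$. With absolute constants we get
\[
  \frac NF\leq|\Omega|
  -\frac{c}{(2\pi)^d}\int|\widehat{1_\Omega}(\xi)|^2\min(|\eta|^2,1)\,d\xi
  +C\sum_{a=1}^k\int_{\partial^*\Omega}|\nu_a|,\qquad\xi=(p,\eta).
\]
This holds in every orthonormal frame, and we average over the frames.
The mean of $|\nu_a|$ is at most $d^{-1/2}$. Next,
$\min(|\eta|^2,1)\geq|\eta|^2|\xi|^{-2}\min(|\xi|^2,1)$, and the mean of
$|\eta|^2|\xi|^{-2}$ is $m/d\geq1/2$. Finally
$\min(|\xi|^2,1)\geq1-e^{-|\xi|^2/2}$. Hence
\begin{equation}
  \label{eq:scaled}
  N\leq F\bigl(|\Omega|-c\,\mathcal H_\Omega(1)+Cd^{-1/2}P(\Omega)\bigr),
\end{equation}
which is \eqref{eq:general} at $\lambda=d/2$. \qed

\section{Heat content and P\'olya's inequality}
\label{sec:convex}

We use the following fact, due to Matheron for convex sets and to
Galerne \cite{Galerne} in general. If $\Omega$ has finite measure and
finite perimeter, then for $z\in\R^d$ and $t>0$,
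\begin{equation}
  \label{eq:covariogram}
  \frac{|\Omega\setminus(\Omega+tz)|}{t}\leq\frac12\int_{\partial^*\Omega}|z\cdot\nu| ,
\end{equation}
and the left side converges to the right side as $t\to0$.

\subsection{Proof of Theorem~\ref{thm:convex}}

We again take $\lambda=d/2$ and bound the number $N$ of eigenvalues
strictly below it. Set $\rho=P(\Omega)/|\Omega|$ and
\[
  \gamma(z)=|\Omega\cap(\Omega+z)|/|\Omega| .
\]
By the Brunn--Minkowski inequality, $\gamma$ is log-concave. Its
logarithm therefore lies below its tangent along each ray from the
origin. By \eqref{eq:covariogram} and Jensen's inequality,
\[
  \gamma(z)\leq\exp\Bigl(-\frac1{2|\Omega|}\int_{\partial\Omega}|z\cdot\nu|\Bigr)
  \leq\frac1{P(\Omega)}\int_{\partial\Omega}e^{-\rho|z\cdot\nu|/2}.
\]
So every rotation invariant random vector $X$ satisfies
\begin{equation}
  \label{eq:jensen}
  \E\,\gamma(X)\leq\E\,e^{-\rho|X_1|/2}.
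\end{equation}

$\bullet$ \emph{Thin domains.} Let
$G_0(\xi)=\bigl(1-\frac12(|\xi|^2-d/2)\bigr)_+$, and let $\check G_0$ be
its convolution kernel. Arguing as in Section~\ref{sec:proof},
\[
  N\leq n(1_\Omega G_01_\Omega)\leq\tr(1_\Omega G_01_\Omega)^2
  =|\Omega|\,\|\check G_0\|_2^2\;\E\,\gamma(X),
\]
where $X$ has density $|\check G_0|^2/\|\check G_0\|_2^2$. By
\eqref{eq:density}, $\|\check G_0\|_2^2\leq CF$. Since $G_0$ is radial
and supported in $|\xi|^2\leq d/2+2$, the density of $X_1$ is at most
\[
  2\,\|\partial_1\check G_0\|_2/\|\check G_0\|_2\leq2\sqrt{(d/2+2)/d}\leq2 .
\]
Then \eqref{eq:jensen} gives $N\leq C|\Omega|F/\rho$. In particular
there is an absolute constant $\rho_0\geq1$ such that
$N\leq|\Omega|F/2$ whenever $\rho\geq\rho_0$.

\smallskip
$\bullet$ \emph{The remaining domains.} If $\rho\leq\rho_0$, inequality
\eqref{eq:jensen} for the Gaussian vector $Z$ gives
\[
  \mathcal H_\Omega(1)\geq|\Omega|\bigl(1-\E\,e^{-\rho|Z_1|/2}\bigr)\geq c\rho\,|\Omega| .
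\]
By \eqref{eq:scaled}, $N\leq|\Omega|F(1-c\rho+Cd^{-1/2}\rho)$ with
absolute constants. For $d\geq d_0$ this is at most
$|\Omega|F(1-c\rho/2)$.

\smallskip
The two cases together give \eqref{eq:convex}. \qed

\subsection{Proof of Corollary~\ref{cor:large}}

$\bullet$ By \eqref{eq:covariogram} and dominated convergence,
$\mathcal H_\Omega(\ell)/\ell$ tends to $P(\Omega)/\sqrt{2\pi}$ as
$\ell\to0$. So \eqref{eq:general} gives
\[
  \limsup_{\lambda\to\infty}
  \frac{N_\Omega(\lambda)-|\Omega|F(\lambda)}{\lambda^{-1/2}F(\lambda)P(\Omega)}
  \leq C-c\sqrt{d/4\pi},
\]
which is negative for $d\geq d_0$.

\smallskip
$\bullet$ Suppose that the ball conditions hold, and let
$\ell\leq r/d$. The map $(y,t)\mapsto y-t\nu(y)$ is injective on
$\partial\Omega\times\,]0,\ell[$, with Jacobian at least
$(1-1/d)^{d-1}\geq1/e$. Its image thus has volume at least
$\ell P(\Omega)/e$. Let $x=y-t\nu(y)$ be a point of this image, $o$ the
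centre of the exterior ball at $y$, and $Z_1$ the component of $Z$ along
$x-o$. If $Z_1\leq-3$ and $|Z|^2\leq2d$, then
\[
  |x+\ell Z-o|^2-r^2\leq r\ell\,\bigl(3+2Z_1+|Z|^2/d\bigr)<0 ,
\]
and $x+\ell Z\notin\Omega$. For large $d$ the probability of this event
is bounded below by an absolute constant. Since $\mathcal H_\Omega$ is
increasing, it follows that
\[
  \mathcal H_\Omega(\ell)\geq c\min(\ell,r/d)\,P(\Omega)\quad\text{for all }\ell>0 .
\]
The gain in \eqref{eq:general} therefore exceeds the loss as soon as
$d\geq d_0$ and $\lambda\geq Cd^2/r^2$. \qed

\begin{rem}
  \label{rem:limits}
  For an arbitrary domain of finite perimeter in large dimension,
  \eqref{eq:general} shows that P\'olya's inequality can fail at
  $\lambda$ only if
  $\mathcal H_\Omega(\sqrt{d/2\lambda})\leq C\lambda^{-1/2}P(\Omega)$.
  This may happen when the boundary has structure at very small scales,
  for instance many tiny holes, and our argument does not cover that
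  case. It also says nothing about small dimensions or Neumann
  conditions.

  The boundary is essential here. The gain in \eqref{eq:general} is of
  first order in the wavelength because $1_\Omega$ is discontinuous. For
  Schr\"odinger operators with smooth potentials the analogous gain is
  only of second order, and the counterpart of \eqref{eq:polya} is false
  in every dimension \cite{HelfferRobert}. See \cite{FHN} for recent
  results on this threshold for the Coulomb potential.
\end{rem}

\end{document}
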